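\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

{\Large\bfseries Lossless Monotone Expanders}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\emph{Abstract.} Dujmovi\'c, Sidiropoulos and Wood deduced from a theorem of Bourgain and Yehudayoff that a union of three monotone matchings can be an expander. We determine asymptotically how well a union of $d$ monotone matchings can expand. We construct $d$-monotone bipartite graphs in which sets of density up to $\Omega_\eps(1/d)$ expand by a factor of $(1-\eps)d$. For expansion from both sides, the optimal factor is $(\frac12+o(1))d$. As a consequence we obtain explicit lossless dimension expanders over every field. We also construct almost Ramanujan $d$-regular graphs from $(2+o(1))d$ monotone matchings, which is asymptotically the fewest possible. The proofs are elementary and include a new proof of the Bourgain--Yehudayoff theorem.

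\section{Introduction}

Let $G$ be a bipartite graph whose colour classes $A$ and $B$ both have $n$ vertices, and let $N(S)$ denote the neighbourhood of a set $S$. Then $G$ is a \emph{bipartite $\eps$-expander} if $|N(S)|\geq(1+\eps)|S|$ whenever $S\subseteq A$ and $|S|\leq n/2$. See \cite{HLW} for background. If the maximum degree is $d$, then
\begin{equation}\label{trivial}
|N(S)|\leq\min\{d|S|,n\}.
\end{equation}
Graphs in which small sets nearly attain this bound are called \emph{lossless}. This paper shows that lossless expansion is compatible with a very restrictive kind of layout.

\subsection{Monotone Layouts}

Suppose that $A$ and $B$ are linearly ordered. A matching is \emph{monotone} if it defines an increasing partial map from $A$ to $B$, and $G$ is \emph{$d$-monotone} if its edges can be covered by $d$ monotone matchings. Dvir and Shpilka \cite{DS} obtained expanders of this type with $d=O(\log n)$, and Dvir and Wigderson \cite{DW} reduced this to an iterated logarithm. Bourgain and Yehudayoff \cite{B,BY} achieved constant $d$ through a deep study of expansion in $\mathrm{SL}_2(\R)$. Theirs appears to be the only known existence proof; see \cite{Dvir}. Dujmovi\'c, Sidiropoulos and Wood \cite{DSW} then found the least constant that works.

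\begin{thm}[\cite{DSW}]\label{three}
For some $\eps>0$, there are infinitely many $3$-monotone bipartite $\eps$-expanders.
\end{thm}

The expansion in these results is only slightly better than $1$. Taking powers gives $d$-monotone graphs in which small sets expand by $d^{c}$, for some small $c>0$. Our main result attains \eqref{trivial} up to a factor of $1-\eps$, except when $|S|$ is within a constant factor of $n/d$.

\begin{thm}\label{main}
There is a constant $C\geq3$ with the following property. For all $\eps\in(0,\frac12]$, all integers $d\geq\eps^{-3C}$ and all sufficiently large $n$, there is a $d$-monotone bipartite graph with $|A|=|B|=n$ such that every $S\subseteq A$ satisfies:
\begin{itemize}
\item[(a)] $|N(S)|\geq(1-\eps)\,d\,|S|$ \ if $d|S|\leq\eps^{C}n$;
\item[(b)] $|N(S)|\geq(1-\eps)\,n$ \ if $d|S|\geq\eps^{-C}n$.
\end{itemize}
For fixed $\eps$ and $d$, the matchings can be computed in time polynomial in $n$.
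\end{thm}

A set of intermediate size has at most $\eps^{2C}n$ vertices, and at least $\eps^Cn/4$ neighbours by (a) applied to a subset. So for $\eps<\frac12$ these graphs are bipartite $(1-2\eps)$-expanders. Optimising $\eps$ in (a) gives small-set expansion $d-d^{1-c}$ for an absolute constant $c>0$.

The expanders of \cite{DSW} expand from both colour classes. With this requirement the optimal factor is halved.

\begin{thm}\label{twosided}
Let $\lfloor d/2\rfloor\geq\eps^{-3C}$, where $\eps\in(0,\frac12]$. For all sufficiently large $n$ there is a $d$-monotone bipartite graph with $|A|=|B|=n$ in which every subset $S$ of either colour class with $d|S|\leq\eps^Cn$ has at least $(1-\eps)\lfloor d/2\rfloor|S|$ neighbours. Conversely, for every $d$-monotone bipartite graph with $|A|=|B|=n$ and every $s\leq n$, one of the colour classes contains $s$ vertices with at most $(\frac d2+1)s$ neighbours.
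\end{thm}

\subsection{Book Embeddings and Queue Layouts}

A $d$-monotone bipartite graph has a $d$-queue layout, and a $d$-page book embedding in which every page is a matching; see \cite{DSW,DW}. Theorem~\ref{main} therefore gives lossless expanders with both kinds of layout.

The $3$-monotone, $3$-page, $2$-queue and $4$-track expanders of \cite{DSW} are built from an arbitrary family of $O(1)$-monotone bipartite expanders. We do not use the Bourgain--Yehudayoff theorem, so all of these results, including Theorem~\ref{three}, now have elementary proofs.

\subsection{Dimension Expanders}

Monotone expanders were introduced in order to construct dimension expanders \cite{DS,DW}. Theorem~\ref{main} gives the following.

\begin{cor}\label{dim}
Let $\eps,d,n$ be as in Theorem~\ref{main}. There are $0/1$ matrices $\Gamma_1,\dots,\Gamma_d$ of order $n$, computable in time polynomial in $n$, such that for every field $\F$ and every subspace $U\subseteq\F^n$ with $\dim U\leq\eps^Cn/d$,
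$$\dim(\Gamma_1U+\dots+\Gamma_dU)\geq(1-\eps)\,d\,\dim U.$$
\end{cor}

Guruswami, Resch and Xing \cite{GRX} constructed lossless dimension expanders over finite fields of size $\Omega(n)$, with the larger range $\dim U\leq(1-\eps)n/d$. They also obtained expansion $\Omega(d)$ over fields of size $n^{\Omega(1)}$. Over a fixed finite field, random matrices expand very well (see \cite{GRX,JR}), but we know of no earlier explicit construction with expansion $\Omega(d)$.

\subsection{Spectral Expansion}

Jeronimo, Mittal, Roy and Wigderson \cite{JMRW} constructed $d$-regular $d^{O(1)}$-monotone graphs with second eigenvalue $d^{1/2+o(1)}$. They raised the problem of achieving this trade-off with respect to the number of monotone matchings. We solve it as follows.

\begin{thm}\label{spectral}
For every $c>0$ and for arbitrarily large $d$, there is an infinite family of $d$-regular $\lfloor(2+c)d\rfloor$-monotone bipartite multigraphs whose biadjacency matrices have second singular value at most $d^{1/2+c}$.
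\end{thm}

\subsection{Discussion}

\paragraph{Tightness:} By \eqref{trivial}, both bounds in Theorem~\ref{main} are optimal up to the factor $1-\eps$. Some gap between (a) and (b) is unavoidable, since a random set of density $1/d$ has at most $3n/4$ neighbours in expectation.

The exponent $\frac12$ in Theorem~\ref{spectral} is optimal by the Alon--Boppana bound. The constant $2$ is also optimal. Number each colour class in order, fix $\omega\in(0,1)$, and consider the edges $xy$ with $|x+y-n|\leq\omega n$. If the second singular value is $o(d)$, then the expander mixing lemma shows that there are $(2\omega-\omega^2+o(1))dn$ such edges. A monotone matching contains at most $\omega n+1$ of them, so $(2-\omega-o(1))d$ matchings are needed.

The constant $C$ that we obtain is enormous. Thus Theorem~\ref{main} concerns large $d$, and we do not improve the expansion constant for $d=3$.

\paragraph{Method:} A cyclic lift with short shifts almost preserves the order of the vertices, but it fails to mix the leading digits of the new coordinate. A tower of such lifts therefore mixes only at alternate scales. Our main idea is to compose two towers with staggered scales, so that each covers the gaps of the other. The shifts become relatively shorter at each level, so the total damage to the order is small.

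\paragraph{Related ideas:} The analysis of a single lift follows Bilu and Linial \cite{BL}. Cyclic lifts were studied in \cite{ACKM,JMOPT}, and lexicographic products of monotone graphs in \cite{DW}. Bourgain and Yehudayoff \cite{BY} also begin with maps close to the identity that contract high frequencies.

Explicit lossless expanders of constant degree, without monotonicity, are due to Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW}. We adapt the later approach of Golowich \cite{Gol} and Cohen, Roth and Ta-Shma \cite{CRT}, which combines a spectral expander with a small lossless gadget. Here the gadget must itself be almost monotone. Theorem~\ref{spectral} uses a product in which at most one factor is wasted, an idea from Ben-Aroya and Ta-Shma \cite{BT}.

\section{Two-Sided Expanders and Dimension Expanders}

We first derive two consequences of Theorem~\ref{main}. The first construction below is from \cite{DSW}, and the second is from \cite{DS}.

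\begin{proof}[Proof of Theorem~\ref{twosided}]
Apply Theorem~\ref{main} with $\lfloor d/2\rfloor$ in place of $d$, and add the inverse of each increasing partial map. This proves the first claim.

For the converse, let $S$ and $T$ consist of the first $s$ vertices of $A$ and $B$ respectively. A monotone matching cannot contain both an edge from $S$ to $B\setminus T$ and an edge from $A\setminus S$ to $T$. So it has at most $s$ edges of these two types. Hence $|N(S)|+|N(T)|\leq2s+ds$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dim}]
Let $\Gamma_i$ be the biadjacency matrix of the $i$-th matching. The \emph{leading position} of a non-zero vector is the largest index of a non-zero entry. A subspace has exactly as many leading positions as its dimension. If $u$ has leading position $x$ and the $i$-th matching sends $x$ to $y$, then $\Gamma_iu$ has leading position $y$, by monotonicity. So if $S$ is the set of leading positions of $U$, then every element of $N(S)$ is a leading position of $\sum_i\Gamma_iU$.
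\end{proof}

\section{Cyclic Lifts}

Write $[n]:=\{0,\dots,n-1\}$. We order $[b]\times[m]$ lexicographically and identify it with $[bm]$. A permutation of $[n]$ has \emph{defect at most $\delta$} if it is increasing on some set of at least $(1-\delta)n$ points. We use the following immediate facts.
\begin{itemize}
\item The cyclic shift of $[n]$ by $c\in[n]$ has defect at most $c/n$.
\item Defect is subadditive under composition.
\item If $h$ has defect at most $\delta$ and every $g_a$ has defect at most $\delta'$, then $(a,x)\mapsto(h(a),g_a(x))$ has defect at most $\delta+\delta'$.
\end{itemize}

We also use the bounded differences inequality \cite{McD}. If $Z$ is a function of independent random variables, and changing the $i$-th variable changes $Z$ by at most $c_i$, then $\Pr(Z\leq\E Z-u)\leq\exp(-2u^2/\sum_i c_i^2)$. In particular, if $Z$ is a sum of $e$ independent complex variables of modulus $1$, then
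\begin{equation}\label{hoeff}
\Pr(|Z-\E Z|>u)\leq4\exp(-u^2/4e).
\end{equation}
Matrix norms are operator norms. The next lemma is essentially due to Bilu and Linial \cite{BL}, and is proved in the appendix.

\begin{lem}\label{converse}
Let $D\geq1$, and let $Y$ be a complex matrix whose rows and columns have $\ell_1$-norm at most $2D$. If $|\one_T^\top Y\one_S|\leq\alpha\sqrt{|S||T|}$ for all $S$ and $T$, then $\|Y\|\leq4(\alpha\ln D+2)$.
\end{lem}

A list $\pi_1,\dots,\pi_D$ of permutations of $[b]$ defines a $D$-regular bipartite multigraph $G$, with an edge $(u,\pi_i(u))$ for all $u$ and $i$. Its biadjacency matrix $M_G$ is the sum of the permutation matrices. Given a \emph{shift} $c_e\in[m]$ for each edge $e$, the \emph{cyclic lift} $G'$ is defined by the permutations
$$(u,z)\mapsto(\pi_i(u),\,z+c_e\bmod m)$$
of $[b]\times[m]$, where $e$ is the $i$-th edge at $u$. Let $V_w$ be the average of the matrices of the cyclic shifts of $[m]$ by $0,\dots,w-1$.

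\begin{lem}\label{lift}
Fix an integer $K\geq2$, and let $D$ be sufficiently large. Let $G$ be as above, with girth greater than $2i$ for some integer $i\geq0$. Suppose that
$$b\geq D^{2i+2},\qquad 4b^2\leq w\leq m,\qquad \log_2(bm)\leq K^i\ln^2D.$$
Then, in time $(bm)^{O(\log D)}$, one can find shifts in $[w]$ such that $G'$ has girth greater than $2i+2$ and
$$\|M_{G'}-M_G\otimes V_w\|\leq\tfrac12\sqrt D\ln^4D.$$
\end{lem}

\begin{proof}
Choose the shifts independently and uniformly from $[w]$. Let $Y:=M_{G'}-M_G\otimes V_w$ and $\alpha:=\sqrt D\ln^2D$ and $\beta:=\lfloor\frac14\sqrt D\ln^4D\rfloor$. We first show that
\begin{equation}\label{tail}
\Pr(\|Y\|>\beta)\leq bm\exp(-\tfrac1{10}K^i\ln^4D).
\end{equation}
The Fourier transform on $\mathbb Z_m$ splits $Y$ into $b\times b$ blocks $Y_\chi$, one for each character $\chi$. An edge $e$ contributes $\chi(c_e)-\E\chi(c_e)$ to the corresponding entry of $Y_\chi$. By Lemma~\ref{converse}, we have $\|Y\|\leq\beta$ provided that
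\begin{equation}\label{disc}
|\one_T^\top Y_\chi\one_S|\leq\alpha\sqrt{|S||T|}
\end{equation}
for all $\chi$ and all sets $S,T$ in opposite colour classes. By Cauchy--Schwarz, it suffices to check this when $S$ and $T$ are non-empty and $G[S\cup T]$ is connected. Let $\sigma:=|S|+|T|$. The number $e(S,T)$ of edges of $G[S\cup T]$ is at most $D\min\{|S|,|T|\}$.

Suppose that $\sigma<K^i$, so $i\geq1$. A graph with girth greater than $2i$ and minimum degree greater than $K$ has at least $K^i$ vertices. So $G[S\cup T]$ is $K$-degenerate, and $e(S,T)\leq2K\max\{|S|,|T|\}$. Multiplying the two bounds gives $e(S,T)\leq\sqrt{2KD|S||T|}$. The left side of \eqref{disc} is at most $2e(S,T)$, so \eqref{disc} holds.

Now suppose that $\sigma\geq K^i$. By \eqref{hoeff}, the probability that \eqref{disc} fails is at most $4\exp(-\alpha^2\sigma/8D)=4\exp(-\frac18\sigma\ln^4D)$. There are at most $2bD^{2\sigma}$ connected sets of size $\sigma$, since each is covered by a walk around a spanning tree. Summing over $\chi$ and $\sigma\geq K^i$ gives \eqref{tail}.

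Let $\kappa:=\lceil\log_2(bm)\rceil$. Then $(2D)^{2\kappa}\leq\exp(5K^i\ln^3D)$ and $bm\leq\exp(K^i\ln^2D)$. Since $\|Y\|\leq2D$ always, \eqref{tail} gives
$$\E\tr(Y^\top Y)^\kappa\leq bm(\beta^{2\kappa}+1)\leq\tfrac14(2\beta)^{2\kappa}.$$
Call a cycle of $G$ of length $2i+2$ \emph{balanced} if the alternating sum of its shifts is $0$ modulo $m$. There are at most $bD^{2i+2}\leq b^2$ cycles of this length, and each is balanced with probability at most $1/w$. Thus
$$\Psi:=\#\{\text{balanced cycles}\}+(2\beta)^{-2\kappa}\tr(Y^\top Y)^\kappa$$
has expectation at most $\frac12$.

Any choice with $\Psi<1$ has $\|Y\|\leq2\beta$ and no balanced cycle. A cycle of $G'$ of length at most $2i+2$ would project to a closed non-backtracking walk in $G$. Since $G$ has girth at least $2i+2$, this walk would be a balanced cycle. So $G'$ has the required girth.

Such a choice is found by the method of conditional expectations. The trace is a sum over at most $bD^{2\kappa}=(bm)^{O(\log D)}$ closed walks in $G$. Each walk contributes the trace of a product of commuting rational circulant matrices, and the conditional expectation of this product factorises over the distinct edges of the walk. The cycle term is computed by convolution.
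\end{proof}

\section{Staggered Towers}\label{towers}

Fix an integer $\rho\geq2$, and let $D$ be a power of $2$ that is sufficiently large in terms of $\rho$. Put
$$L:=D^{2\rho},\qquad\lambda:=D^{-1/2}\ln^4D.$$
For some $J\geq2\rho$, let $n_j:=L^{2^j}$ for $0\leq j<J$, and let $n=n_J$ be a multiple of $n_{J-1}$ with $n_{J-1}^2\leq n\leq n_{J-1}^4$. Call such an integer $n$ \emph{admissible}. For every large $x$, there is an admissible integer between $x$ and $x+\sqrt x$.

Divide $[n]$ into $n_j$ equal intervals, called \emph{$j$-cells}. Let $P_j$ be the orthogonal projection of $\R^n$ onto the vectors that are constant on $j$-cells. Thus $P_J=I$. The projections $Q_j:=P_{j+1}-P_j$ are mutually orthogonal.

For $p\in[\rho]$, a \emph{tower of phase $p$} is built as follows. Start with any $D$ permutations of $[n_p]$. For each $j=p,p+\rho,p+2\rho,\dots$ less than $J$, let $j':=\min\{j+\rho,J\}$, and take a cyclic lift with $b:=n_j$ and $m:=n_{j'}/b$. If $j=J-1$, use zero shifts. Otherwise choose the shifts by Lemma~\ref{lift}, with
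$$K:=2^\rho,\qquad i:=(j-p)/\rho,\qquad w:=m/\sqrt b.$$
The hypotheses of that lemma hold. The girth condition follows by induction, starting from the vacuous case $i=0$. We have $b\geq D^{2i+2}$ since $2^j\geq i+1$. We have $w\geq b^{5/2}\geq4b^2$ since $m\geq b^3$. Finally, $\log_2(bm)\leq2^{j+\rho+1}\log_2L\leq K^i\ln^2D$.

The result is a list of $D$ permutations of $[n]$, computed in polynomial time for fixed $D$. Each acts on the $p$-cells as its initial permutation. Within each $p$-cell it has defect at most $\sum_jn_j^{-1/2}\leq2/\sqrt L$. Let $T_p$ be the average of their matrices, and let
$$F_p:=\sum\{Q_j:p<j<J,\ j\not\equiv p\bmod\rho\}.$$

\begin{lem}\label{tower}
$\|T_pF_p\|\leq\lambda$ and $\|F_pT_p\|\leq\lambda$.
\end{lem}

\begin{proof}
For $j\equiv p\pmod\rho$, the permutations map $j$-cells onto $j$-cells, so $T_p$ commutes with $P_j$. Hence the ranges of the projections $P_{j'}-P_j$, one for each lift, are mutually orthogonal and invariant under $T_p$ and $T_p^\top$. So it suffices to treat one lift. The part of $F_p$ belonging to it is $P_{j'}-P_{j+1}$, which is zero if $j=J-1$. Assume $j\leq J-2$.

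Identify the range of $P_{j'}$ with $\R^b\otimes\R^m$. On this space $T_p$ acts as $M_{G'}/D$, which is within $\lambda/2$ of $(M_G/D)\otimes V_w$. Since $n_{j+1}=b^2$, we have $P_{j'}-P_{j+1}=I\otimes\Pi$, where $\Pi$ projects onto the vectors that sum to zero on each of the $b$ consecutive intervals of length $m/b$.

Let $f$ be in the range of $\Pi$. Each entry of $V_wf$ is an average of $f$ over a cyclic window of length $w=\sqrt b\cdot m/b$. Complete intervals contribute nothing. The remaining part of the window has at most $m/b$ points, which lie in the two intervals containing its ends. Each interval contains $2m/b$ window ends in total. By Cauchy--Schwarz,
$$\|V_wf\|^2\leq\frac{2(m/b)^2}{w^2}\|f\|^2=\frac2b\|f\|^2.$$
The same holds for $V_w^\top$. Since $\|M_G\|=D$ and $\sqrt{2/b}\leq\lambda/2$, the lemma follows.
\end{proof}

We now compose two towers. From here until Section~\ref{specproof}, admissibility refers to $\rho=2$.

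\begin{lem}\label{base}
Let $D$ be a sufficiently large power of $2$, let $\delta\in[1/D,1]$ be a power of $\frac12$, and let $n$ be admissible. There is a list of $D^{10}$ permutations of $[n]$, computable in polynomial time for fixed $D$, such that:
\begin{itemize}
\item each is a permutation of defect at most $4/D^2$ followed by a cyclic shift by less than $\delta n$;
\item the average of their matrices is $X+E$, where $\|E\|\leq D^{-1/3}$ and all entries of $X$ lie in $[0,1/(\delta n)]$.
\end{itemize}
If $\delta=1$, then all entries of $X$ equal $1/n$.
\end{lem}

\begin{proof}
Take $\rho=2$, so $L=D^4$ and $n_1=D^8$. Build towers of phases $0$ and $1$, starting from identity permutations. Then $I=P_1+F_0+F_1$ and $T_1P_1=P_1$. Hence
$$T_1T_0=P_1T_0+T_1(F_0T_0)+(T_1F_1)T_0.$$
By Lemma~\ref{tower}, the last two terms have total norm at most $2\lambda\leq D^{-1/3}$.

Let $R$ be the average of the matrices of the cyclic shifts by $tn/n_1$, for $t\in[\delta n_1]$. Every entry of $RP_1$ is $0$ or $1/(\delta n)$, and no entry is $0$ if $\delta=1$. Since $T_0$ is doubly stochastic, $X:=RP_1T_0$ has the stated properties. Finally, $RT_1T_0$ is the average of $\delta D^{10}$ permutations of the required form. List each of them $1/\delta$ times.
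\end{proof}

\section{The Gadget}

This section constructs an almost monotone lossless graph whose size depends only on $d$ and $\eps$. A \emph{$(k,\ell)$-system on $[m]$} is a family of permutations $h_{j,t}$ of $[m]$, where $j\in[k]$ and $t\in[\ell]$. For $W\subseteq[k]\times[m]$, let
$$\Gamma(W):=\{h_{j,t}(a):(j,a)\in W,\ t\in[\ell]\}.$$
For a positive integer $M$, the system is \emph{$(M,\beta)$-lossless} if $|\Gamma(W)|\geq(1-\beta)\ell|W|$ whenever $|W|\leq M$.

\begin{lem}\label{extend}
Let $\gamma,\tau,\theta\in(0,\frac12]$, and let $q$, $\gamma q$ and $\tau q$ be positive integers with $2\theta^2\ell\geq q\ln(3kmq)$. For every $(M,\beta)$-lossless $(k,\ell)$-system on $[m]$, there are shifts $c_{j,t,a}\in[\gamma q]$ such that the system
$$(a,z)\mapsto(h_{j,t}(a),\,z+c_{j,t,a}\bmod q)$$
on $[m]\times[q]$ is $(\tau qM,\ 2\tau/\gamma+\beta/\tau+\theta)$-lossless.
\end{lem}

\begin{proof}
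For $f:[k]\times[m]\to[0,1]$ and $y\in[m]$, let $\Lambda_f(y)$ be the sum of $f(j,a)$ over all triples $(j,t,a)$ with $h_{j,t}(a)=y$. Write $x_+:=\max\{x,0\}$. We claim that
\begin{equation}\label{overload}
\sum_y(\Lambda_f(y)-1)_+\leq\beta\ell\sum f\qquad\text{whenever }\sum f\leq M.
\end{equation}
If $f=\one_W$, then the left side is $\ell|W|-|\Gamma(W)|$, so \eqref{overload} holds. The left side is convex in $f$, and the polytope of allowed functions has $0/1$ vertices. This proves the claim.

Choose the shifts independently and uniformly, and let $\Gamma'$ refer to the new system. Fix $W\subseteq[k]\times[m]\times[q]$ of size $s$, where $1\leq s\leq\tau qM$. Define
$$W_{j,a}:=\{z:(j,a,z)\in W\},\qquad f(j,a):=|W_{j,a}|/q,\qquad g:=\min\{f/\tau,1\}.$$
Then $\sum g\leq s/(\tau q)\leq M$.

The part of $\Gamma'(W)$ with first coordinate $y$ is the union of the sets $W_{j,a}+c_{j,t,a}$ over the triples with $h_{j,t}(a)=y$. Single out a largest of these sets, and let $f_y$ be its density in $[q]$. Call a point of any other set \emph{lost} if it also lies in a second set. The size of the union is at least $q\Lambda_f(y)$ minus the number of lost points. By independence of the shifts, each point is lost with probability at most $\Lambda_f(y)/\gamma$.

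If $\Lambda_f(y)\leq2\tau$, then the expected number of lost points is at most $(2\tau/\gamma)\,q\Lambda_f(y)$. Suppose that $\Lambda_f(y)>2\tau$. At most $q(\Lambda_f(y)-f_y)$ points are lost, and we claim that
$$\Lambda_f(y)-f_y\leq\Lambda_g(y)-1.$$
If $f_y\geq\tau$, this holds because the largest set contributes $1$ to $\Lambda_g(y)$, and $g\geq f$. If $f_y<\tau$, then $\Lambda_g(y)-1=\Lambda_f(y)/\tau-1\geq\Lambda_f(y)/(2\tau)\geq\Lambda_f(y)$.

Now sum over $y$, using $\sum_yq\Lambda_f(y)=\ell s$ and \eqref{overload} for $g$. We obtain
$$\E|\Gamma'(W)|\geq(1-2\tau/\gamma-\beta/\tau)\,\ell s.$$
Changing $c_{j,t,a}$ changes $|\Gamma'(W)|$ by at most $|W_{j,a}|$, and $\sum_{j,t,a}|W_{j,a}|^2\leq\ell qs$. So $|\Gamma'(W)|$ falls more than $\theta\ell s$ below its mean with probability at most $\exp(-2\theta^2\ell s/q)\leq(3kmq)^{-s}$. There are at most $(kmq)^s$ sets of size $s$, and $\sum_{s\geq1}3^{-s}<1$. Hence some choice of shifts works for every $W$.
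\end{proof}

\begin{lem}\label{gadget}
Let $\gamma\leq\frac18$ be a power of $\frac12$, let $\beta_0:=\gamma^{5^{1000}}$, and let $d\geq\beta_0^{-20}$. Put $\ell:=\lfloor d^{1/3}\rfloor$ and $k:=\lfloor d/\ell\rfloor$. There is an $(M,\gamma)$-lossless $(k,\ell)$-system on some $[m]$ such that:
\begin{itemize}
\item $m$ is a power of $2$, with $m\geq d^{125}$ and $M\geq\gamma\beta_0m/(2\ell)$;
\item every $h_{j,t}$ has defect at most $1001\gamma$;
\item $[m]=[q_0]\times[m/q_0]$ for some multiple $q_0$ of $1/\gamma$, and $h_{j,t}$ adds $t$ modulo $q_0$ to the first coordinate.
\end{itemize}
\end{lem}

\begin{proof}
Let $q_0$ be the least power of $2$ that is at least $\ell/\gamma$. The system $h_{j,t}(a):=a+t$ on $[q_0]$ is $(1,0)$-lossless, and its maps have defect at most $\gamma$. Let $q$ be the power of $2$ in $(d^{1/8},2d^{1/8}]$, and let $\beta_u:=\gamma^{5^{1000-u}}$.

For $u=1,\dots,1000$, apply Lemma~\ref{extend} with $\tau=\beta_u^3$ and $\theta=\beta_u^2$. Both are at least $\beta_0\geq d^{-1/20}$, so $\tau q$ and $\gamma q$ are positive integers. Also $2\theta^2\ell\geq d^{7/30}$, whereas $q\ln(3kmq)\leq400d^{1/8}\ln d$ at every step. So the lemma applies. Since $\beta_{u-1}=\beta_u^5$, the loss after step $u$ is at most
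$$2\beta_u^3/\gamma+\beta_u^2+\beta_u^2\leq4\beta_u^2\leq\beta_u.$$
Each step adds at most $\gamma$ to the defect. At the end, $m=q_0q^{1000}$ and $M=q^{1000}\prod_{u\geq1}\beta_u^3\geq\beta_0m/q_0$. The result follows since $q_0\leq2\ell/\gamma$.
\end{proof}

The gadget does not depend on $n$, so it can be found by exhaustive search.

\section{The Main Proofs}

\subsection{Vertex Expansion}

We treat small and large sets separately. For fixed parameters, both constructions take time polynomial in $n$.

\begin{lem}\label{small}
There is a constant $C_1\geq1$ such that the following holds. If $\alpha\leq\frac1{16}$ is a power of $\frac12$, $d\geq\alpha^{-C_1}$, and $n$ is sufficiently large, then there is a $d$-monotone bipartite graph with $|A|=|B|=n$ such that $|N(S)|\geq(1-3\alpha)d|S|$ for all $S\subseteq A$ with $d|S|\leq\alpha^{C_1}n$.
\end{lem}

\begin{proof}
Let $\gamma:=2^{-11}\alpha^2$, so $\gamma\geq\alpha^5$. For large enough $C_1$, Lemma~\ref{gadget} applies and $\alpha^{C_1}\leq\gamma^3\beta_0/2$. Take $k,\ell,m,M$ and $h_{j,t}$ from that lemma. Let $D$ be the power of $2$ in $[d^3,2d^3)$, and choose an admissible $n'$ with
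$$(1-\alpha)mn'\leq n\leq(1-\alpha/2)mn'.$$
Apply Lemma~\ref{base} to $n'$ with $\delta=\gamma$. Index the resulting permutations as $(g_u)_{u\in\F}$, where $\F$ is the field of order $D^{10}$. Each has defect at most $2\gamma$, and $\|E\|\leq1/d$.

Identify $[k]$ with a subset of $\F$. Both $|\F|^4$ and $m$ are powers of $2$, and $|\F|^4\leq d^{125}\leq m$. So we may assign to each $a\in[m]$ a polynomial $\phi_a$ over $\F$ of degree at most $3$, using every such polynomial equally often. Define $k\ell\leq d$ permutations of $[m]\times[n']$ by
$$\pi_{j,t}(a,x):=\big(h_{j,t}(a),\,g_{\phi_a(j)}(x)\big).$$
Each has defect at most $1003\gamma\leq\alpha^2/2$. Let $G_0$ be the multigraph that they define.

Let $S\subseteq[m]\times[n']$ with $d|S|\leq\alpha^{C_1}n$. The bound on $M$ gives $|S|\leq\gamma^2Mn'/k$. We claim that
\begin{equation}\label{claim}
|N_{G_0}(S)|\geq(1-5\gamma)k\ell|S|.
\end{equation}
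For $y\in[n']$, let
$$W_y:=\{(j,a):(a,g_{\phi_a(j)}^{-1}(y))\in S\}.$$
Then $\sum_y|W_y|=k|S|$ and $|N_{G_0}(S)|=\sum_y|\Gamma(W_y)|$. Let $H:=\{y:|W_y|>M\}$, so $|H|\leq k|S|/M\leq\gamma^2n'$.

Let $p(x)$ be the proportion of $u\in\F$ with $g_u(x)\in H$. Then $\sum_xp(x)=|H|$. Lemma~\ref{base} gives $p(x)\leq\gamma+|(E^\top\one_H)(x)|$. So at most $|H|/(\gamma d)^2$ points $x$ have $p(x)>2\gamma$.

Let $Z(a,x)$ be the number of $j\in[k]$ with $g_{\phi_a(j)}(x)\in H$. For fixed $x$ and uniformly random $a$, this is a sum of $k$ four-wise independent indicators of mean $p(x)$. Its fourth central moment is at most $kp(x)+3k^2p(x)^2\leq4k^2p(x)$. So if $p(x)\leq2\gamma$, then
$$\Pr_a\big(Z(a,x)>3\gamma k\big)\leq\frac{4p(x)}{\gamma^4k^2}.$$
Hence the number of pairs $(a,x)$ with $Z(a,x)>3\gamma k$ is at most
$$\frac{m|H|}{\gamma^2d^2}+\frac{4m|H|}{\gamma^4k^2}\leq\frac{5m|S|}{\gamma^4kM}\leq\frac{10\,\ell\,|S|}{\gamma^5\beta_0k}\leq\gamma|S|,$$
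where the last step uses $\ell/k\leq2d^{-1/3}\leq2\beta_0^6$. Since $Z\leq k$ always,
$$\sum_{y\in H}|W_y|=\sum_{(a,x)\in S}Z(a,x)\leq4\gamma k|S|.$$
For $y\notin H$ we have $|\Gamma(W_y)|\geq(1-\gamma)\ell|W_y|$. Summing proves \eqref{claim}.

It remains to make the matchings monotone. Delete at most $\alpha^2mn'/2$ edges of each $\pi_{j,t}$ so that what remains is increasing. At least $(1-\alpha/2)mn'\geq n$ left vertices lose at most $\alpha k\ell$ edges. Let $A$ consist of $n$ of them.

On the right, delete every vertex whose $[q_0]$-coordinate is divisible by $1/\alpha$. By the last property in Lemma~\ref{gadget}, each left vertex loses at most $k(\alpha\ell+1)$ further edges. There remain $(1-\alpha)mn'\leq n$ right vertices. Add isolated vertices to obtain $B$ with $|B|=n$.

The resulting graph is $d$-monotone. By \eqref{claim}, every $S\subseteq A$ in the stated range satisfies
$$|N(S)|\geq(1-5\gamma-2\alpha-1/\ell)\,k\ell\,|S|\geq(1-3\alpha)d|S|,$$
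since $1/\ell\leq\gamma$ and $k\ell\geq(1-\gamma)d$.
\end{proof}

\begin{lem}\label{large}
There is a constant $C_2$ such that, for all $\sigma\in(0,\frac12]$ and all sufficiently large $n$, there is a $\lfloor\sigma^{-C_2}\rfloor$-monotone bipartite graph with $|A|=|B|=n$ in which every $S\subseteq A$ with $|S|\geq\sigma n$ has at least $(1-\sigma)n$ neighbours.
\end{lem}

\begin{proof}
Apply Lemma~\ref{base} with $\delta=1$, with the least permitted $D\geq(8/\sigma^2)^3$, and with an admissible $n'\in[n,2n]$. After deleting at most $4n'/D^2$ edges, each permutation is a union of two monotone matchings. The resulting graph is $2D^{10}$-monotone.

Let $|S|\geq\sigma n$, and let $Y$ be the set of right vertices with no neighbour in $S$. Every original edge between $S$ and $Y$ was deleted. So
$$\frac{|S||Y|}{n'}-D^{-1/3}n'\leq\one_Y^\top(X+E)\one_S\leq\frac{4n'}{D^2}.$$
Hence $|S||Y|\leq8D^{-1/3}n^2\leq\sigma^2n^2$, and $|Y|\leq\sigma n$. Now restrict both colour classes to $[n]$.
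\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\alpha$ be the largest power of $\frac12$ with $\alpha\leq\eps/8$, so $\alpha\geq\eps^5$. Let $\sigma:=\alpha^{C_1}/4$, and put
$$d_3:=\lfloor\sigma^{-C_2}\rfloor,\qquad d_1:=\lfloor(1-\alpha)d\rfloor,\qquad d_2:=\lfloor\alpha d/d_3\rfloor.$$
If $C$ is large enough, then $\eps^C\leq\alpha^{C_1}$, and $d\geq\eps^{-3C}$ implies $d_1\geq d_2\geq\eps^Cd\geq\alpha^{-C_1}$. Let $G_1$ and $G_2$ be given by Lemma~\ref{small} with $d_1$ and $d_2$ matchings. Let $G_3$ be given by Lemma~\ref{large}.

Let $G$ consist of the matchings of $G_1$, together with every composition of a matching of $G_2$ followed by a matching of $G_3$. A composition of increasing partial maps is increasing, and $d_1+d_2d_3\leq d$. So $G$ is $d$-monotone.

Part (a) holds in $G_1$, since $(1-3\alpha)d_1\geq(1-\eps)d$. For (b), suppose that $d|S|\geq\eps^{-C}n$. Then $d_2|S|\geq n$, so $S$ has a subset of size $\lfloor\alpha^{C_1}n/d_2\rfloor$. This subset has at least $\sigma n$ neighbours in $G_2$. These in turn have at least $(1-\sigma)n\geq(1-\eps)n$ neighbours in $G_3$.
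\end{proof}

\subsection{Spectral Expansion}\label{specproof}

\begin{proof}[Proof of Theorem~\ref{spectral}]
Fix an integer $r\geq5$ with $1/r<c$. Use the notation of Section~\ref{towers} with $\rho:=r^2$ and $n=n_{J-1}^2$. Let $d:=D^r$, so $\sqrt L=d^r$. Call $[n]$ the only $(-1)$-cell, and define $P_{-1}$ and $Q_{-1}$ accordingly. All operators below act on the vectors with sum zero, so $I=Q_{-1}+\dots+Q_{J-1}$.

For each $p\in\{0,r,\dots,(r-1)r\}$, build a tower of phase $p$. Start it from $D$ cyclic shifts of $[n_p]$ whose average has norm at most $\lambda$. Random shifts have this property, by \eqref{hoeff} and a union bound over the $n_p=D^{O_r(1)}$ characters. Let $B_p$ be the sum of the $Q_j$ with $j\geq0$ and $j\equiv p\pmod\rho$. Then $I-B_p=(P_p-P_{-1})+F_p$, and $T_p$ commutes with $P_p$. By Lemma~\ref{tower},
\begin{equation}\label{good}
\|T_p(I-B_p)\|\leq\lambda.
\end{equation}

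We next show that $T_p$ hardly moves mass between distant scales. Let $U$ be the matrix of a permutation in the tower, or of its inverse, and let $0\leq j<J$. Take consecutive terms $j_0\leq j<j_1$ of the sequence $-1,p,p+\rho,\dots,J$. The permutation maps each $j_0$-cell onto a $j_0$-cell, shifting its $j_1$-cells cyclically. So the image of a $j$-cell is a cyclic interval of a $j_0$-cell, and it partly covers at most two $(j+1)$-cells. If $f$ is constant on $j$-cells, then $Uf$ is constant on every $(j+1)$-cell that is not partly covered in this way. Hence
$$\|(I-P_{j+1})UP_j\|^2\leq2n_j/n_{j+1}=2/n_j.$$
Summing the norms over $j$, for both $U$ and $U^{-1}$, shows that $T_p$ is within $\theta:=6/\sqrt L$ of an operator $T_p'$ with $Q_iT_p'Q_j=0$ whenever $|i-j|\geq2$.

Expand the product of the $r$ operators $T_p=T_pB_p+T_p(I-B_p)$ into $2^r$ terms. By \eqref{good}, each of the $r+1$ terms with at most one factor $T_pB_p$ has norm at most $\lambda^{r-1}$. Any other term contains projections $B_p$ and $B_{p'}$ with $p\neq p'$, separated by at most $r-1$ of the operators $T_\bullet$. The indices occurring in $B_p$ differ by at least $r$ from those in $B_{p'}$. So the term vanishes if each $T_\bullet$ is replaced by $T'_\bullet$, and its norm is at most $(1+\theta)^r-1\leq2r\theta$. For large $D$, the product therefore has norm at most
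$$(r+1)\lambda^{r-1}+2^{r+1}r\theta\leq D^{-(r-2)/2}.$$
Thus the $d$ composite permutations define a $d$-regular multigraph $G_0$ whose biadjacency matrix is within $\mu:=d^{1/2+1/r}$ of the matrix with all entries $d/n$.

Each permutation in a tower preserves the cyclic order of $[n]$ outside a set of $2n/\sqrt L$ points. So each composite does so outside a set of $2rn/d^r$ points, and there it is a union of two monotone matchings. Let $Z_0$ be the union of these $d$ exceptional sets of left vertices. Then $|Z_0|\leq n/d^3$, and $G_0-Z_0$ is $2d$-monotone.

It remains to restore regularity. Delete $Z_0$, and then repeatedly delete any vertex with more than $4\mu$ edges to deleted vertices. At most $|Z_0|$ further vertices are deleted. Otherwise some set $Z$ of size $2|Z_0|$ spans more than $2\mu|Z|$ edges, whereas the norm bound allows at most $d|Z|^2/4n+\mu|Z|/2\leq\mu|Z|$. Now equalise the colour classes by deleting at most $2|Z_0|$ vertices from the larger one, no two with a common neighbour. They can be chosen greedily, since $2|Z_0|d^2\leq2n/d$. More than $n/2$ vertices remain on each side, and each has lost at most $\Delta:=\lfloor4\mu\rfloor+1$ edges.

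List the vertices of each colour class in order, repeating each vertex once for every edge that it has lost. The two lists have the same length. Join their $i$-th entries by a new edge, for each $i$. The graph is now $d$-regular. The new edges with $i$ in a fixed residue class modulo $\Delta$ form a monotone matching, so the graph is $(2d+\Delta)$-monotone. Its biadjacency matrix is within $\mu+\Delta\leq6\mu$ of a matrix of rank one. For large $D$ we have $\Delta\leq cd$ and $6\mu\leq d^{1/2+c}$. Letting $J$ grow gives an infinite family.
\end{proof}

\section{Open Problems}

A set of $s$ left vertices that is connected through common neighbours has at most $(d-1)s+1$ neighbours. So the best conceivable expansion for small sets is $d-1-o(1)$, which random $d$-regular graphs achieve. Can $d$-monotone graphs achieve it for every $d\geq3$? In particular, can small sets in a $3$-monotone graph expand by a factor close to $2$? Theorem~\ref{main} reaches only $d-d^{1-c}$, and only for large $d$.

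Similarly, can the bound in Theorem~\ref{spectral} be improved to $O(\sqrt d)$, or to $(2+o(1))\sqrt d$?

Finally, can the range in Corollary~\ref{dim} be extended to $\dim U\leq(1-\eps)n/d$ over every field? The random-set argument in the introduction shows that Theorem~\ref{main} cannot be extended this far.

\appendix
\section{From Discrepancy to Norm}

\begin{proof}[Proof of Lemma~\ref{converse}]
First let $x$ and $y$ be non-negative unit vectors. Put $S_s:=\{u:x_u>s\}$ and $T_t:=\{v:y_v>t\}$. Then $\int_0^\infty s|S_s|\,ds=\int_0^\infty t|T_t|\,dt=\frac12$, and
$$y^\top Yx=\int_0^\infty\!\!\int_0^\infty\one_{T_t}^\top Y\one_{S_s}\,ds\,dt.$$
Where $t<s/D$, bound the integrand by $2D|S_s|$. This region contributes at most $1$ in absolute value. By symmetry, so does the region where $s<t/D$. Elsewhere, bound the integrand by
$$\alpha\sqrt{|S_s||T_t|}\leq\frac\alpha2\Big(\frac st|S_s|+\frac ts|T_t|\Big).$$
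This region contributes at most $\alpha\ln D$. So $|y^\top Yx|\leq\alpha\ln D+2$.

A complex unit vector is a combination, with coefficients $\pm1$ and $\pm\sqrt{-1}$, of four non-negative vectors whose norms sum to at most $2$. The lemma follows.
\end{proof}

\end{document}
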